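\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\bZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cC{\mathcal{C}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\lin}{_{\mathrm{L}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Collapse or scattering]{Collapse or scattering for co-rotational\\ wave maps in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study co-rotational wave maps from $\bR^{1+3}$ to $\bS^3$, a problem which is supercritical for the conserved energy. For smooth finite energy data of any size, and without assuming a bound on a critical norm, we prove that the solution either scatters, or blows up at a finite time $T_+$ with energy comparable to $T_+-t$ inside the backward light cone. If the topological degree is not zero, then the solution blows up in both time directions, and its lifespan is at most an absolute constant times its energy. We also show that every weak solution of bounded energy scatters.
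\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
A wave map $\Psi:\bR^{1+3}\to\bS^3\subset\bR^4$ is a solution of the Euler--Lagrange equation for the action $\iint(|\nabla\Psi|^2-|\partial_t\Psi|^2)\ud x\ud t$. We assume that $\Psi$ is co-rotational,
\[
\Psi(t,r\omega)=(\omega\sin\psi(t,r),\cos\psi(t,r)),\qquad r\ge0,\ \omega\in\bS^2,
\]
in which case the equation reads
\begin{equation}\label{eq:wm}
\partial_t^2\psi-\partial_r^2\psi-\frac2r\partial_r\psi+\frac{\sin2\psi}{r^2}=0.
\end{equation}
We write $\bs\psi=(\psi,\partial_t\psi)$ and
\[
E(\bs\psi;R):=\frac12\int_0^R\Big((\partial_t\psi)^2+(\partial_r\psi)^2+\frac{2\sin^2\psi}{r^2}\Big)r^2\ud r,\qquad E(\bs\psi):=E(\bs\psi;\infty).
\]
Replacing $\psi$ by $\psi(t/\lambda,r/\lambda)$ preserves \eqref{eq:wm} and multiplies $E$ by $\lambda$. Thus the energy has the dimension of a length, and the problem is supercritical.

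If the energy is finite, then $\psi$ tends to a multiple of $\pi$ as $r\to\infty$. We subtract this multiple. The resulting states form the space $\cE$ of radial pairs in $\dot H^1\times L^2(\bR^3)$, with the norm
\[
\|(\psi_0,\psi_1)\|_\cE^2:=\int_0^\infty\big((\partial_r\psi_0)^2+\psi_1^2\big)r^2\ud r.
\]
By the inequalities of Hardy and Cauchy--Schwarz, $\bs\psi_0=(\psi_0,\psi_1)\in\cE$ satisfies
\begin{equation}\label{eq:radial}
\|\bs\psi_0\|_\cE^2\le2E(\bs\psi_0)\le9\|\bs\psi_0\|_\cE^2,\qquad|\psi_0(r)|\le r^{-1/2}\|\bs\psi_0\|_\cE.
\end{equation}

We call $\bs\psi_0\in\cE$ \emph{regular} if the corresponding data $(\Psi_0,\Psi_1)$ are smooth and $\nabla\Psi_0,\Psi_1\in H^s(\bR^3)$ for all $s\geq0$. Then $\psi_0(0)=n\pi$ for an integer $n$, which is, up to orientation, the \emph{degree} of $\Psi_0$. Regular data, imposed at $t=0$, give rise to a unique \emph{regular solution} on a maximal interval $(T_-,T_+)$. Its energy and degree are conserved.

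A \emph{weak solution} is a function $\psi$ with $\bs\psi\in L^\infty(\bR;\cE)$ which solves \eqref{eq:wm} in the sense of distributions on $\bR\times(0,\infty)$. We always take the representative for which $t\mapsto\bs\psi(t)\in\cE$ is weakly continuous, and we set $E_*:=\sup_tE(\bs\psi(t))$.

The linearization of \eqref{eq:wm} at zero is
\begin{equation}\label{eq:lin}
\partial_t^2\psi\lin-\partial_r^2\psi\lin-\frac2r\partial_r\psi\lin+\frac{2}{r^2}\psi\lin=0,
\end{equation}
which says that $\psi\lin/r$ is a radial free wave on $\bR^{1+5}$. Accordingly, the critical norm is
\[
\|\bs\psi_0\|_\cC:=\|(\psi_0/r,\psi_1/r)\|_{\dot H^{3/2}\times\dot H^{1/2}(\bR^5)}.
\]
A regular solution \emph{scatters} if $T_+=\infty$, $n=0$, and there is a solution $\psi\lin$ of \eqref{eq:lin} such that
\[
\lim_{t\to\infty}\big(\|\bs\psi(t)-\bs\psi\lin(t)\|_\cE+\|\bs\psi(t)-\bs\psi\lin(t)\|_\cC\big)=0.
\]

\subsection{Soliton resolution, self-similar blow-up and conditional theorems}
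In two space dimensions, where the energy is critical, large equivariant wave maps are by now well understood. Jendrej and Lawrie \cite{JL-two} showed that a decomposition into at most two harmonic maps and radiation, known along a sequence of times, holds for all times, because two bubbles cannot collide elastically. The full soliton resolution was then proved in \cite{DKMM} in the co-rotational case and in \cite{JL} in every equivariance class. Towers of bubbles are constructed in \cite{JKr,KP,HK}.

In three dimensions, \eqref{eq:wm} has no non-constant static solution of finite energy. Soliton resolution therefore predicts that every global solution scatters. Since a map of non-zero degree cannot disperse, it also predicts that every such map becomes singular. This collapse is suggested by Derrick's scaling argument \cite{Derrick}, it underlies the theory of cosmic textures \cite{Turok,TS}, and it is seen in the numerical work of Bizo\'n, Chmaj and Tabor \cite{BCT}.

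The existing theorems on large solutions of \eqref{eq:wm} are of two kinds. The first kind concerns special solutions and their perturbations. Shatah \cite{Shatah} found a self-similar singularity, given by $2\arctan(r/(T-t))$ \cite{TS}, and Bizo\'n \cite{Bizon} found infinitely many others. The explicit one is stable \cite{Donninger,CDX}, even without symmetry \cite{DM}. See \cite{BD} for the stability of large solutions which are global to the future.

The second kind is conditional. Dodson and Lawrie \cite{DL} proved that a solution whose critical norm stays bounded is global and scatters; see also \cite{DKM-super,LR} for related equations. Unconditional resolution has been obtained after changing the model so that the origin becomes harmless, by removing a ball \cite{KLS} or by adding the Skyrme term \cite{Jeong}.

The difficulty with \eqref{eq:wm} itself is that a topologically non-trivial configuration of size $\lambda$ need only have energy $O(\lambda)$. Conservation of energy does not prevent a smooth solution from shrinking forever, or from returning infinitely often to ever smaller scales.

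\subsection{Statement of the results}
Our main result applies to all regular data.

\begin{mainthm}\label{thm:main}
There are absolute constants $c_*,C_*>0$ such that every regular solution of \eqref{eq:wm} satisfies one of the following alternatives:
\begin{enumerate}[(i)]
\item (Scattering) $T_+=\infty$, the degree is zero, and $\bs\psi$ scatters.
\item (Collapse at the self-similar rate) $T_+<\infty$, and for all $t$ sufficiently close to $T_+$,
\[
c_*(T_+-t)\le E(\bs\psi(t);T_+-t)\le C_*(T_+-t).
\]
\end{enumerate}
If the degree is not zero, then $T_+-T_-\le C_*E(\bs\psi)$.
\end{mainthm}

Theorem~\ref{thm:main} is deduced from two further results. The first holds for any continuation of bounded energy past the singularities. No energy inequality is required.

\begin{mainthm}\label{thm:weak}
Let $\psi$ be a weak solution of \eqref{eq:wm}.
\begin{enumerate}[1.]
\item (Unwinding.) For every $\eps>0$ there is $C_\eps$, depending only on $\eps$, such that
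\[
\big|\{t\in\bR:\ \sup\nolimits_{r>0}|\psi(t,r)|>\eps\}\big|\le C_\eps E_*.
\]
\item (Scattering in energy.) There is a finite energy solution $\psi\lin$ of \eqref{eq:lin} such that $\|\bs\psi(t)-\bs\psi\lin(t)\|_\cE\to0$ as $t\to\infty$.
\end{enumerate}
\end{mainthm}

The second bounds the time at which a first singularity can appear in terms of the data.

\begin{mainthm}\label{thm:time}
There is an absolute constant $\eta>0$ with the following property. Let $(\psi_0,\psi_1)$ be regular data, and let $R>0$ satisfy
\begin{equation}\label{eq:R}
E(\bs\psi_0)\le\eta R,\qquad\sup_{r\ge R}|r\psi_1+\partial_r(r\psi_0)|\le\eta.
\end{equation}
Then either $T_+\le2R$, or the solution scatters.
\end{mainthm}

For regular data, $r\psi_1+\partial_r(r\psi_0)$ belongs to $H^1(1,\infty)$, so \eqref{eq:R} holds for all large $R$.

\subsection{Comments on the results}
To our knowledge, it was not known that a global solution of \eqref{eq:wm} must scatter, nor that non-zero degree forces blow-up. A bound on the lifespan in terms of the energy alone has to be linear, by scaling. For the harmonic map heat flow, blow-up caused by topology was proved by Chen and Ding \cite{CD} using a monotonicity formula.

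The rate in (ii) is that of the self-similar solutions. It may be compared with the blow-up rate found by Merle and Zaag \cite{MZ} for subconformal wave equations. Their proof rests on a Lyapunov functional in similarity variables, and we know of no such functional for \eqref{eq:wm}.

Theorem~\ref{thm:time} has a consequence for the threshold of blow-up. Among regular data of degree zero, those with $T_+=\infty$ form an open set for the norm of $\bs\psi_0/r$ in $(\dot H^1\cap\dot H^2)\times H^1(\bR^5)$. Indeed, the strict versions of \eqref{eq:R} and the condition $T_+>2R$ are open (see (L2) below). Hence, along a continuous path from scattering data to blow-up data, the first solution which does not scatter blows up in finite time. This agrees with the picture proposed in \cite{BCT}.

We do not prove that blow-up solutions converge to a self-similar profile, as conjectured in \cite{BCT}. Also, (ii) determines the rate of the local energy, not that of $\|\nabla\Psi(t)\|_{L^\infty}$. The constants $c_*$, $C_*$, $C_\eps$ and $\eta$ come from a compactness argument.

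\subsection{Comments on the proofs}
As in \cite{JL-two}, the radiation is extracted once for all times, and the dynamics is then constrained by a form of inelasticity. Here inelasticity means that a solution which is far from the vacuum at some scale must emit or absorb radiation. In three dimensions, \emph{power} is invariant under scaling. A non-trivial configuration therefore radiates at an average rate bounded from below independently of its size, and it can do so only for a total time $O(E)$.

The precise statement is Proposition~\ref{prop:eps}: if the maximal function of the radiated power is small at $t_0$, then $\psi(t_0,\cdot)$ is uniformly small. We prove it by rescaling at the largest scale where smallness fails. The energy of the rescaled solutions is unbounded, and the nonlinearity accumulates logarithmically along light rays. Lemma~\ref{lem:strip} shows that this accumulation is nearly the same on neighboring rays, which is enough to pass to the limit.

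The upper bound in (ii) comes from a separate observation. The quantity $r(\partial_t+\partial_r)\psi$ satisfies a closed estimate, which gives an a priori bound at the critical scaling (Proposition~\ref{prop:typeI}).

Several ideas are borrowed. Radiation fields go back to Friedlander \cite{Friedlander}. Lemma~\ref{lem:rigid} is a rigidity statement of the type introduced by Duyckaerts, Kenig and Merle \cite{DKM}, and its proof follows the outline of \cite{KLS,DL}. The function $\Phi$ in its last step is classical; compare \cite{LR}. Maximal functions of the radiation field were used by Shen \cite{Shen} for the energy-critical wave equation. The passage from a local smallness criterion to a bound on the set of bad times is modeled on partial regularity theory \cite{CKN}.

\section{Preliminaries}
Throughout, $A\lesssim B$ means $A\le CB$ with $C$ absolute, unless stated otherwise. We set
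\begin{equation}\label{eq:h}
h(\psi):=2\psi-\sin2\psi,\qquad\text{so that}\quad|h(\psi)|\le4\min(|\psi|,|\psi|^3),\quad|h'(\psi)|\le4\min(1,\psi^2).
\end{equation}

\subsection{Local theory}
We use the following standard facts. For the first two, see \cite{STZ}, \cite[Chapter 8]{ShSt} and \cite{DL}. The third is Kato smoothing for the wave equation; see \cite{KY,BPST,DAncona}.
\begin{enumerate}[(L1)]
\item Regular solutions have finite speed of propagation. If $T_+<\infty$, then $\nabla_{t,x}\Psi$ is unbounded on $[0,T_+)\times\{|x|\le a\}$ for every $a>0$.
\item In degree zero, the radial function $w=\psi/r$ on $\bR^{1+5}$ solves $(\partial_t^2-\Delta)w=r^{-3}h(rw)$. This equation is locally well-posed in $\dot H^{3/2}\times\dot H^{1/2}$, with persistence of regularity. In particular, $T_+$ is lower semicontinuous for the norm of $\cC$, and if $T_+<\infty$, then $\bs\psi(t)$ has no limit in $\cC$ as $t\to T_+$.
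\item If $(\partial_t^2-\Delta)z=g$ on $I\times\bR^5$ and $t_0\in I$, then
\[
\sup_{t\in I}\|\bs z(t)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\big\||x|^{-1}z\big\|_{L^2(I\times\bR^5)}\lesssim\|\bs z(t_0)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\big\||x|g\big\|_{L^2(I\times\bR^5)}.
\]
\end{enumerate}

We mostly work with $u:=r\psi$. It satisfies $\int_0^\infty(\partial_ru)^2\ud r=\int_0^\infty(\partial_r\psi)^2r^2\ud r$ and
\begin{equation}\label{eq:u}
\partial_t^2u-\partial_r^2u=-\frac{\sin2\psi}{r}=-\frac{2u}{r^2}+\frac{h(\psi)}r.
\end{equation}
For a weak solution, $u$ is continuous on $\bR\times[0,\infty)$ and $u(t,0)=0$. The next lemma goes back to \cite{Shatah}.

\begin{lemma}\label{lem:extend}
The restriction of a regular solution to a closed interval contained in $(T_-,T_+)$ extends to a weak solution on $\bR$ with $E_*=E(\bs\psi)$.
\end{lemma}

\begin{proof}
Starting from a finite endpoint of the interval, solve
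\[
\partial_t^2u-\partial_r^2u+\mathbf 1_{\{r>1/j\}}\,r^{-1}\sin(2u/r)=0,\qquad u(t,0)=0.
\]
By Hardy's inequality the nonlinearity is globally Lipschitz from the energy space to $L^2$, so the solution $u_j$ is global. Its conserved energy is at most $E(\bs\psi)$. A subsequence of $(u_j)$ converges locally uniformly, and weakly in the energy space. The limit solves \eqref{eq:u}, has the same data, and has energy at most $E(\bs\psi)$ at every time. We glue it to the regular solution.
\end{proof}

\subsection{Radiation fields}
Let $\tau=t-r$ and $\sigma=t+r$. Square brackets indicate null coordinates, so that $\phi[\tau,\sigma]=\phi(t,r)$. Set
\[
p:=\partial_tu+\partial_ru=2\partial_\sigma u,\qquad q:=\partial_tu-\partial_ru=2\partial_\tau u.
\]
Then \eqref{eq:u} becomes
\begin{equation}\label{eq:null}
\partial_\tau p=\partial_\sigma q=-\frac{\sin2\psi}{\sigma-\tau}.
\end{equation}
For a weak solution we define
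\[
I_-[\tau,\sigma]:=\int_{-\infty}^\tau\frac{\sin2\psi[\tau',\sigma]}{\sigma-\tau'}\ud\tau',\qquad I_+[\tau,\sigma]:=\int_\sigma^\infty\frac{\sin2\psi[\tau,\sigma']}{\sigma'-\tau}\ud\sigma'.
\]
These are the integrals of $\sin2\psi$ against $\mathrm d\rho/\rho$ along the light rays joining $(t,r)$ to past and future infinity, $\rho$ being the radius. By \eqref{eq:radial}, they are continuous for $r>0$ and
\begin{equation}\label{eq:I}
|I_\pm(t,r)|\lesssim(E_*/r)^{1/2}.
\end{equation}
Between the radii $r$ and $r'$ on its ray, $I_\pm$ changes by at most $|\log(r/r')|$. Hence $|I_\pm|\le C(E_*)+|\log r|$.

\begin{lemma}\label{lem:rad}
For every weak solution there are $G_\pm\in L^2(\bR)$ with $\|G_\pm\|_{L^2}^2\le4E_*$ such that
\begin{equation}\label{eq:rad}
p=G_-(\sigma)-I_-,\qquad q=G_+(\tau)+I_+.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:null}, $\partial_\tau(p+I_-)=0$, so $p+I_-$ is a locally square integrable function $G_-$ of $\sigma$. For fixed $K$, \eqref{eq:I} gives $\|G_-\|_{L^2(-K,K)}\le\liminf_{t\to-\infty}\|p(t)\|_{L^2}\le(4E_*)^{1/2}$. The argument for $q$ is the same.
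\end{proof}

By continuity, \eqref{eq:rad} holds on every time slice, and it can be integrated along every null segment, up to the axis. In particular,
\begin{equation}\label{eq:int}
u[\tau,\sigma]=\frac12\int_\tau^\sigma\big(G_-(\sigma')-I_-[\tau,\sigma']\big)\ud\sigma'.
\end{equation}
If $\psi$ is replaced by $\psi(t_1+\lambda t,\lambda r)$, then $G_\pm(s)$ is replaced by $G_\pm(t_1+\lambda s)$. Time reversal exchanges $G_-(s)$ and $-G_+(-s)$, so each statement below has a counterpart for $G_+$.

\subsection{Estimates in a null strip}
The constants in the next two lemmas do not depend on the energy.

\begin{lemma}\label{lem:strip}
Let $\psi$ be a weak solution, let $J=[s-\ell,s+\ell]$, and set
\begin{equation}\label{eq:dN}
\delta:=\Big(\frac1\ell\int_JG_-^2\Big)^{1/2},\qquad N:=\sup\{|\psi[\tau,\sigma]|:\ \sigma\in J,\ \tau\le s-3\ell\}.
\end{equation}
Then, for $\lambda\ge3$ and $\tau=s-\lambda\ell$,
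\begin{align}
\sup_J|I_-[\tau,\cdot]|&\lesssim(\delta+N)\log\lambda,\label{eq:sup}\\
\osc_J\psi[\tau,\cdot]+\osc_JI_-[\tau,\cdot]&\lesssim(\delta+N)\frac{\log\lambda}{\lambda}.\label{eq:osc}
\end{align}
\end{lemma}

\begin{proof}
We may take $s=0$ and $\ell=1$. Let $M:=\sup_J|I_-[-3,\cdot]|$, which is finite. For $\sigma\in J$ we have
\begin{equation}\label{eq:drift}
|I_-[-\lambda,\sigma]-I_-[-3,\sigma]|\le2N\log\lambda.
\end{equation}
By \eqref{eq:rad}, $\osc_Ju[-\lambda,\cdot]\lesssim\delta+M+N\log\lambda$. Since $\psi=2u/(\sigma+\lambda)$ and $|u|\lesssim N\lambda$ on this segment,
\[
\osc_J\psi[-\lambda,\cdot]\lesssim\lambda^{-1}(\delta+M+N\log\lambda).
\]
Thus the integrand defining $I_-$ has oscillation $\lesssim\lambda^{-2}(\delta+M+N\log\lambda)$ at $\tau'=-\lambda$. Integrating, we obtain
\[
\osc_JI_-[-\lambda,\cdot]\lesssim\lambda^{-1}(\delta+M+N\log\lambda).
\]
It remains to prove that $M\lesssim\delta+N$. By \eqref{eq:rad},
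\[
\Big|\int_JI_-[-3,\sigma]\ud\sigma\Big|=\Big|\int_JG_--2\big(u[-3,1]-u[-3,-1]\big)\Big|\lesssim\delta+N.
\]
Together with \eqref{eq:drift}, this gives, for any $\lambda\ge3$,
\[
M\lesssim\delta+N\log\lambda+\osc_JI_-[-\lambda,\cdot]\lesssim\delta+N\log\lambda+M/\lambda.
\]
We take for $\lambda$ a large absolute constant and absorb the last term.
\end{proof}

For $G\in L^2(\bR)$, let
\begin{equation}\label{eq:free}
\psi^G(t,r):=\frac1{2r^2}\int_{t-r}^{t+r}(s-t)G(s)\ud s.
\end{equation}
Direct differentiation shows that $\psi^G$ solves \eqref{eq:lin}. Given a point $(t,r)$ with $r>0$, we write
\[
J:=[t-r,t+r],\qquad\Sigma(t,r):=\{[\tau,\sigma]:\ \sigma\in J,\ \tau\le t-r\}.
\]
Let $H(\rho)$ be the maximum of $|h(\psi)|$ over the points of $\Sigma(t,r)$ of radius $\rho$. For $\lambda\ge3$, let $\psi^\sharp(\lambda):=\max_J|\psi[t-\lambda r,\cdot]|$.

\begin{lemma}\label{lem:rep}
Let $\psi$ be a weak solution, and let $\delta,N$ be given by \eqref{eq:dN} with $s=t$ and $\ell=r$. Then
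\begin{gather}
|\psi(t,r)-\psi^{G_-}(t,r)|\le\frac1r\int_0^\infty H(\rho)\ud\rho,\label{eq:crude}\\
|\psi(t,r)|\lesssim\delta+\frac1r\int_0^{2r}H(\rho)\ud\rho+(\delta+N)\int_3^\infty\psi^\sharp(\lambda)^2\,\frac{\log\lambda}{\lambda^2}\ud\lambda.\label{eq:fine}
\end{gather}
\end{lemma}

\begin{proof}
We may take $(t,r)=(0,1)$. On $\Sigma(0,1)$, consider the Riemann function
\[
\mu[\tau,\sigma]:=\frac{1-\tau\sigma}{\sigma-\tau}=\sigma+\frac{1-\sigma^2}{\sigma-\tau}.
\]
We have $|\mu|\le1$, because $(\sigma-\tau)^2-(1-\tau\sigma)^2=(\tau^2-1)(1-\sigma^2)\ge0$. Moreover, $\mu=1$ for $\tau=-1$, $\partial_\tau\mu=0$ for $\sigma=\pm1$, and
\[
\partial_\tau\partial_\sigma\mu+\frac{2\mu}{(\sigma-\tau)^2}=0,\qquad\text{whereas}\qquad\partial_\tau\partial_\sigma u+\frac{2u}{(\sigma-\tau)^2}=\frac{h(\psi)}{2(\sigma-\tau)}.
\]
By \eqref{eq:rad} we may differentiate under the integral for $\tau<-1$. An integration by parts in $\sigma$ yields
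\[
\frac{\mathrm d}{\mathrm d\tau}\int_{-1}^1\mu\,\partial_\sigma u\ud\sigma=\frac12\int_{-1}^1\frac{\mu\,h(\psi)}{\sigma-\tau}\ud\sigma.
\]
As $\tau\to-1$, the integral on the left tends to $\psi(0,1)$, by \eqref{eq:int} and dominated convergence. As $\tau\to-\infty$, it tends to $\frac12\int_{-1}^1\sigma G_-(\sigma)\ud\sigma$, by \eqref{eq:I}. Therefore
\begin{equation}\label{eq:rep}
\psi(0,1)=\psi^{G_-}(0,1)+\frac12\int_{-\infty}^{-1}\int_{-1}^1\frac{\mu\,h(\psi)}{\sigma-\tau}\ud\sigma\ud\tau.
\end{equation}
The double integral converges absolutely, by \eqref{eq:radial} and \eqref{eq:h}.

On the set of points of $\Sigma(0,1)$ of radius $\rho$, the variable $\sigma$ ranges over an interval of length at most $2\rho$. Passing to the variables $(\sigma,\rho)$ gives \eqref{eq:crude}. It also bounds the contribution of $\tau\in[-3,-1]$ to \eqref{eq:rep} by $\int_0^2H$.

For $\tau=-\lambda\le-3$ we have $\mu/(\sigma-\tau)=\sigma/\lambda+O(\lambda^{-2})$. Since $\sigma$ has mean zero on $[-1,1]$, \eqref{eq:h} and \eqref{eq:osc} give
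\[
\Big|\int_{-1}^1\frac{\mu\,h(\psi)}{\sigma-\tau}\ud\sigma\Big|\lesssim\frac{\psi^\sharp(\lambda)^2}{\lambda}\osc_J\psi[-\lambda,\cdot]+\frac{\psi^\sharp(\lambda)^3}{\lambda^2}\lesssim(\delta+N)\psi^\sharp(\lambda)^2\frac{\log\lambda}{\lambda^2}.
\]
Finally, $|\psi^{G_-}(0,1)|\lesssim\delta$, and \eqref{eq:fine} follows.
\end{proof}

\section{Solutions with small radiation}

\subsection{Rigidity}
The following lemma does not assume that the energy is finite.

\begin{lemma}\label{lem:rigid}
Let $u=r\psi$ be continuous on $\bR\times[0,\infty)$, with $u(t,0)=0$, and let $u$ solve \eqref{eq:u} in the sense of distributions for $r>0$. Assume that
\begin{enumerate}[(a)]
\item $|\partial_tu|+|\partial_ru|\le C(1+|\log r|)$ almost everywhere,
\item $u$ is bounded,
\item $\|\partial_ru\|_{L^\infty(\bR\times(R,\infty))}\to0$ as $R\to\infty$.
\end{enumerate}
Then $u=0$.
\end{lemma}

\begin{proof}
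In this proof, constants may depend on $u$, but not on $t$.

\textbf{Step 1.} Let $f:=h(\psi)/r$. By (b), $|f|\lesssim r^{-4}$. The function $\chi:=\partial_ru+u/r$ satisfies
\[
(\partial_t^2-\partial_r^2)\chi=\partial_rf+f/r.
\]
Set $Wg(t,r):=\frac12\int_r^\infty\int_{t-(\rho-r)}^{t+(\rho-r)}g(s,\rho)\ud s\ud\rho$, so that $(\partial_r^2-\partial_t^2)Wg=g$. Then $Kf:=-\partial_rWf-W(f/r)$ solves the same equation as $\chi$, and
\begin{equation}\label{eq:K}
|Kf(t,r)|\le2\int_r^\infty\sup_s|f(s,\rho)|\ud\rho.
\end{equation}
The difference $d:=\chi-Kf$ is a free wave in one dimension. Hence, for each $\lambda>0$,
\[
d(t,r)=d(t+\lambda,r+\lambda)+d(t-\lambda,r+\lambda)-d(t,r+2\lambda)\quad\text{a.e.}
\]
By (b), (c) and \eqref{eq:K}, the right-hand side tends to zero uniformly as $\lambda\to\infty$. So $\chi=Kf$, that is,
\begin{equation}\label{eq:ru}
\partial_r(ru)=rKf.
\end{equation}

\textbf{Step 2.} By \eqref{eq:K} and \eqref{eq:ru}, $\partial_r(ru)=O(r^{-2})$. Thus $ru(t,r)=a(t)+O(r^{-1})$ for a bounded continuous function $a$. We test \eqref{eq:u} against $\phi(t)\zeta(r/R)$, where $\phi\in C_c^\infty(\bR)$, $\zeta\in C_c^\infty(1,2)$ and $\int\zeta(r)r^{-1}\ud r=1$. The term $\partial_t^2u$ contributes $\int a\phi''+O(R^{-1})$, and the other terms contribute $O(R^{-2})$. Letting $R\to\infty$, we get $a''=0$. Being bounded, $a$ is constant.

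\textbf{Step 3.} Fix $b\in\bR$, and set
\[
z(t,r):=u(t+b,r)-u(t,r),\qquad Z(R):=\sup_{t\in\bR,\ r\ge R}r|z(t,r)|.
\]
By Step 2, $Z(R)$ is finite for $R>0$ and tends to zero as $R\to\infty$. By \eqref{eq:h} and (b),
\[
|f(t+b,\rho)-f(t,\rho)|\lesssim\rho^{-4}|z(t,\rho)|\le\rho^{-5}Z(\rho).
\]
The operator $K$ is linear and commutes with time translations, so \eqref{eq:K} and \eqref{eq:ru} give $|\partial_r(rz)|\lesssim r^{-3}Z(r)$. Hence $Z(R)\lesssim\int_R^\infty r^{-3}Z(r)\ud r$, and $Z=0$ by Gronwall's lemma. We conclude that $\psi$ does not depend on $t$.

\textbf{Step 4.} Now $(r^2\psi')'=\sin2\psi$. Therefore $\Phi:=r^4(\psi')^2-2r^2\sin^2\psi$ satisfies $\Phi'=-4r\sin^2\psi$. As $r\to\infty$ we have $\psi=O(r^{-2})$ and $r\psi'=\chi-2\psi=O(r^{-2})$, so $\Phi\to0$. As $r\to0$ we have $r^2\psi'=ru'-u\to0$ by (a), so again $\Phi\to0$. Thus $\sin\psi\equiv0$. Since $\psi$ vanishes at infinity, $\psi=0$.
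\end{proof}

\subsection{The smallness criterion}
For a weak solution, define the maximal radiated power by
\[
P(t):=\sup_{\ell>0}\frac1{2\ell}\int_{t-\ell}^{t+\ell}(G_+^2+G_-^2)\ud s.
\]
By Lemma~\ref{lem:rad} and the Hardy--Littlewood maximal theorem,
\begin{equation}\label{eq:HL}
|\{t:P(t)>\gamma\}|\lesssim E_*/\gamma\qquad\text{for all }\gamma>0.
\end{equation}

\begin{proposition}\label{prop:eps}
For every $\eps>0$ there is $\gamma(\eps)>0$ with the following property. If $\psi$ is a weak solution and $P(t_0)\le\gamma(\eps)$, then
\[
|\psi(t,r)|<\eps\qquad\text{whenever }r>0\text{ and }r\ge|t-t_0|.
\]
\end{proposition}

\begin{proof}
We may assume that $\eps$ is smaller than an absolute constant. If the claim fails, then there are weak solutions $\psi_j$ and numbers $1\ge\kappa_j\to0$ such that $P_j(0)\le\kappa_j^2$ and the set
\[
\{(t,r):\ r>0,\ r\ge\kappa_j|t|,\ |\psi_j(t,r)|\ge\eps\}
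\]
is not empty. By \eqref{eq:radial}, this set contains a point $(t_j,r_j)$ with the largest possible radius. We replace $\psi_j$ by $\psi_j(t_j+r_jt,r_jr)$. Since $|t_j|/r_j\le\kappa_j^{-1}$, the new solutions satisfy
\begin{equation}\label{eq:pick}
|\psi_j(0,1)|\ge\eps,\qquad|\psi_j(t,r)|\le\eps\quad\text{for }r>1+\kappa_j|t|,
\end{equation}
and, for every fixed $L$,
\begin{equation}\label{eq:G0}
\int_{-L}^L(G_{+,j}^2+G_{-,j}^2)\le2(L+\kappa_j^{-1})\kappa_j^2\to0.
\end{equation}

\textbf{Step 1: compactness.} Fix $\ell\ge2$, and let $s$ range over a bounded set. For large $j$, the whole strip $\{|\sigma-s|\le\ell,\ \tau\le s-3\ell\}$ lies in the region $r>1+\kappa_j|t|$. So Lemma~\ref{lem:strip} applies to $\psi_j$ with $N\le\eps$ and $\delta\to0$, and so does its time reversal.

Taking $\ell=2$ and $\lambda=3$ in \eqref{eq:sup}, we bound $I_{\pm,j}$ at radius $3$. Following the rays from there, we see that on every bounded subset of $\bR\times(0,\infty)$, for large $j$,
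\[
|I_{\pm,j}|\le C+|\log r|,
\]
with $C$ absolute. By \eqref{eq:rad}, \eqref{eq:int} and \eqref{eq:G0}, the functions $u_j$ are bounded in $C^{1/2}$ on compact subsets of $\bR\times[0,\infty)$. Moreover, on bounded time intervals and for large $j$,
\begin{equation}\label{eq:core}
|\psi_j(t,r)|\lesssim r^{-1/2}\qquad\text{for }r\le1.
\end{equation}
After extraction, $u_j\to u=r\psi$ locally uniformly. The limit solves \eqref{eq:u}, vanishes on the axis, and satisfies condition (a) of Lemma~\ref{lem:rigid}. By \eqref{eq:pick}, $|\psi(0,1)|=\eps$ and $|\psi|\le\eps$ for $r\ge1$. It suffices to verify (b) and (c), for then Lemma~\ref{lem:rigid} gives a contradiction.

\textbf{Step 2: proof of (b).} For $r\ge1$, let $m(r):=\sup\{|\psi(t,\rho)|:t\in\bR,\ \rho\ge r\}$. This function is non-increasing and at most $\eps$. Fix $t\in\bR$ and $r\ge2$, and apply \eqref{eq:fine} to $\psi_j$. Both integrals pass to the limit by dominated convergence, thanks to \eqref{eq:pick} and \eqref{eq:core}. The points which enter $\psi^\sharp$ have radius at least $r$, so we obtain
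\[
|\psi(t,r)|\lesssim\frac1r\Big(1+\int_1^{2r}m^3\Big)+\eps\,m(r)^2\lesssim\frac{A(r)}r+\eps^2m(r),\qquad A(r):=1+\int_1^rm^3.
\]
The function $A(r)/r$ is non-increasing, since $A(r)\ge rm(r)^3$. Taking the supremum over all times and all larger radii, and absorbing the last term, we find
\[
m(r)\le CA(r)/r
\]
with $C$ absolute. This bound is trivial for $1\le r\le2$. Hence $A'\le C\eps^2A/r$, so $A(r)\le r^{1/2}$ if $\eps$ is small. Then $m(r)\lesssim r^{-1/2}$, so $A$ is bounded and $m(r)\lesssim r^{-1}$. Together with (a), this proves (b).

\textbf{Step 3: proof of (c).} Let $\ell\ge2$, $J=[s-\ell,s+\ell]$ and $\tau=s-\lambda\ell$ with $\lambda\ge3$. By \eqref{eq:rad} and \eqref{eq:G0}, $p[\tau,\cdot]$ is the weak limit on $J$ of $-I_{-,j}[\tau,\cdot]$. By \eqref{eq:osc}, its essential oscillation on $J$ is $O(\lambda^{-1}\log\lambda)$. Its mean on $J$ is
\[
\ell^{-1}\big(u[\tau,s+\ell]-u[\tau,s-\ell]\big)=O(\ell^{-1}),
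\]
by (b). Given $\tau$ and $s$ with $r=(s-\tau)/2$ large, choose $\ell=r^{1/2}$. This shows that $|p|\lesssim r^{-1/2}\log r$ for large $r$, uniformly in time. The same holds for $q$ by time reversal, and (c) follows.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
By Proposition~\ref{prop:eps}, the set in part 1 is contained in $\{P>\gamma(\eps)\}$. So part 1 follows from \eqref{eq:HL}.

We turn to part 2, where constants may depend on $E_*$. Let $\psi\lin:=\psi^{G_+}$ and $u\lin:=r\psi\lin$. From \eqref{eq:free},
\begin{equation}\label{eq:uL}
(\partial_t\pm\partial_r)u\lin(t,r)=G_+(t\pm r)-\frac1{2r}\int_{t-r}^{t+r}G_+\mp\psi\lin(t,r),\qquad|\psi\lin(t,r)|\le\frac1{2r}\int_{t-r}^{t+r}|G_+|.
\end{equation}
By Hardy's inequality, $\psi\lin$ has finite energy and
\[
\|\nabla_{t,r}u\lin(t)\|_{L^2(0,R)}\lesssim\|G_+\|_{L^2(t-R,t+R)}\to0\qquad\text{as }t\to\infty,
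\]
for each fixed $R$.

The same local decay holds for $u$. Indeed, fix $\rho>0$ and $\eps>0$. The set $\{P>\gamma(\eps)\}$ has finite measure, so for every large $t$ there is $t_0\in[t-\rho,t]$ outside it. Proposition~\ref{prop:eps} gives $|\psi(t,\rho)|<\eps$. Thus $\psi(t,\rho)\to0$. By dominated convergence, $I_\pm(t,r)\to0$ for each $r>0$, and then $I_\pm(t,\cdot)\to0$ in $L^2(0,R)$. By \eqref{eq:rad}, $\|\nabla_{t,r}u(t)\|_{L^2(0,R)}\to0$.

It remains to estimate $z:=u-u\lin$ for $r\ge R\ge1$. By the time reversal of \eqref{eq:crude}, together with \eqref{eq:radial} and \eqref{eq:h},
\[
|z(t,r)|\lesssim\int_0^\infty\min(\rho^{-1/2},\rho^{-3/2})\ud\rho\lesssim1.
\]
Consequently $\sin2\psi-2\psi\lin=2z/r-h(\psi)=O(r^{-1})$ for $r\ge1$. The function $u\lin$ satisfies \eqref{eq:rad} with $2\psi\lin$ in place of $\sin2\psi$, and by \eqref{eq:uL} both of its radiation fields equal $G_+$. Subtracting, we get, uniformly in $t$ and for $r\ge1$,
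\[
(\partial_t-\partial_r)z=O(r^{-1}),\qquad(\partial_t+\partial_r)z=(G_--G_+)(t+r)+O(r^{-1}).
\]
It follows that $\limsup_{t\to\infty}\|\nabla_{t,r}z(t)\|_{L^2(0,\infty)}\lesssim R^{-1/2}$. We let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Let $\eps>0$ be a small absolute constant, and let $\eta$ be small depending on $\eps$. Assume that $T_+>2R$.

\textbf{Step 1.} We claim that the degree is zero and that
\begin{equation}\label{eq:small}
|\psi|\le\eps\qquad\text{on }[2R,T_+)\times[0,\infty).
\end{equation}
Fix $T'\in(2R,T_+)$, and extend $\psi|_{[0,T']}$ to a weak solution by Lemma~\ref{lem:extend}. By \eqref{eq:rad} at $t=0$, \eqref{eq:I} and \eqref{eq:R},
\begin{equation}\label{eq:Gsmall}
|G_-|\lesssim\eta^{1/2}\qquad\text{a.e. on }[R,\infty).
\end{equation}
By \eqref{eq:HL} and \eqref{eq:R}, there is $t_0\in[R,2R]$ with $P(t_0)\le\gamma(\eps)$. Hence $|\psi|<\eps$ for $r\ge|t-t_0|$, $r>0$. Letting $r\to0$ at $t=t_0$, we see that the degree is zero.

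Suppose that $|\psi|\ge\eps$ somewhere in $[t_0,T']\times[0,\infty)$. The set of such points is compact. Let $(t_1,r_1)$ be one of them with $t_1$ minimal. Then $r_1>0$ and $t_1-r_1>t_0$. Every point $(t,r)$ of $\Sigma(t_1,r_1)$ satisfies $t\le t_1$ and $t+r>t_0$. So either $t\in[t_0,t_1]$, or $r>|t-t_0|$. In both cases $|\psi(t,r)|\le\eps$. Now \eqref{eq:fine} and \eqref{eq:Gsmall} give
\[
\eps=|\psi(t_1,r_1)|\lesssim\eta^{1/2}+\eps^3,
\]
which is a contradiction. Since $T'$ was arbitrary, \eqref{eq:small} is proved.

\textbf{Step 2.} Let $w=\psi/r$ and $g:=r^{-3}h(rw)$, viewed as functions on $\bR^{1+5}$. By \eqref{eq:h} and \eqref{eq:small}, for $t\ge2R$,
\[
|x||\nabla g|\lesssim\eps^2\big(r^{-1}|\partial_rw|+r^{-2}|w|\big).
\]
Hardy's inequality $\int_0^\infty w^2\ud r\le4\int_0^\infty(\partial_rw)^2r^2\ud r$ yields
\[
\big\||x|\nabla g(t)\big\|_{L^2(\bR^5)}\lesssim\eps^2\big\||x|^{-1}\nabla w(t)\big\|_{L^2(\bR^5)}.
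\]
The right-hand side is bounded on compact subintervals of $[2R,T_+)$, because the solution is regular. We apply (L3) to the components of $\nabla w$ on $[2R,T']$, absorb the source term, and let $T'\to T_+$. This gives
\[
|x|\nabla g\in L^2([2R,T_+)\times\bR^5).
\]
Let $S(t)$ denote the flow of \eqref{eq:lin}, which is isometric on $\cC$. Applying (L3) on $[t,t']$ to the Duhamel term, we see that $S(-t)\bs\psi(t)$ is Cauchy in $\cC$ as $t\to T_+$. By (L2), $T_+=\infty$. By Lemma~\ref{lem:extend} and Theorem~\ref{thm:weak}, $S(-t)\bs\psi(t)$ also converges in $\cE$. The two limits agree as distributions, so the solution scatters.
\end{proof}

For the blow-up rate we need an a priori bound on
\[
B:=r(\partial_t+\partial_r)\psi=p-\psi=(\sigma-\tau)\partial_\sigma\psi.
\]

\begin{proposition}\label{prop:typeI}
Let $\psi$ be a regular solution with $T:=T_+<\infty$. Then there is $\tau_*<T$ such that
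\[
|B|\le12,\qquad r|\partial_rp|\le14\qquad\text{for }\tau_*\le\tau<\sigma<T.
\]
\end{proposition}

\begin{proof}
We work in the region $0\le\tau<\sigma<T$, where $\psi$ is smooth. By \eqref{eq:null},
\begin{equation}\label{eq:p0}
p[\tau,\sigma]=p[0,\sigma]-\int_0^\tau\frac{\sin2\psi[\tau',\sigma]}{\sigma-\tau'}\ud\tau'.
\end{equation}
The function $p[0,\cdot]$ is Lipschitz on $[0,T]$, with some constant $L$, since it involves only times $t\le T/2$. The integrand satisfies
\begin{equation}\label{eq:dint}
\Big|\partial_\sigma\Big(\frac{\sin2\psi}{\sigma-\tau}\Big)\Big|\le\frac{2|B|+1}{(\sigma-\tau)^2}.
\end{equation}

Put $\ell:=\sigma-\tau$. Since $u$ vanishes on the axis, $\psi[\tau,\sigma]$ is the mean of $p[\tau,\cdot]$ over $[\tau,\sigma]$. Therefore
\[
B[\tau,\sigma]=\frac1\ell\int_\tau^\sigma\big(p[\tau,\sigma]-p[\tau,\sigma']\big)\ud\sigma'.
\]
We insert \eqref{eq:p0}. For $\tau'\ge\tau-4\ell$ we use only $|\sin2\psi|\le1$. This range contributes at most
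\[
\frac2\ell\int_\tau^\sigma\log\Big(1+\frac{4\ell}{\sigma'-\tau}\Big)\ud\sigma'\le2\log5+2.
\]
For $\tau'\le\tau-4\ell$ we use \eqref{eq:dint}. The result is
\begin{equation}\label{eq:B}
|B[\tau,\sigma]|\le L\ell+2\log5+2+\ell\int_0^{(\tau-4\ell)_+}\frac{1+2\max_{[\tau,\sigma]}|B[\tau',\cdot]|}{(\tau-\tau')^2}\ud\tau'.
\end{equation}

For $\sigma_1<T$, let $b$ be the supremum of $|B|$ over $0\le\tau<\sigma\le\sigma_1$, which is finite. By \eqref{eq:B},
\[
b\le LT+2\log5+2+(1+2b)/4.
\]
Thus $B$ is bounded in the whole region.

Next, let $\beta:=\lim_{\tau_1\to T}\sup\{|B[\tau,\sigma]|:\tau_1\le\tau<\sigma<T\}$. As $\tau\to T$ we have $\ell\to0$, so for fixed $\tau_1<T$ the contribution of $\tau'\le\tau_1$ to \eqref{eq:B} tends to zero. Hence $\beta\le2\log5+2+(1+2\beta)/4$, and so $\beta<11$. This proves the first bound.

Choose $\tau_1<T$ such that $|B|\le12$ for $\tau\ge\tau_1$. By \eqref{eq:p0} and \eqref{eq:dint},
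\[
|\partial_\sigma p|\le C_\psi+\frac{25}{\sigma-\tau}\qquad\text{for }\tau\ge\frac{\tau_1+T}{2},
\]
where $C_\psi$ depends on the solution. Also, $|\partial_\tau p|\le(\sigma-\tau)^{-1}$ by \eqref{eq:null}. Since $\partial_r=\partial_\sigma-\partial_\tau$ and $\sigma-\tau=2r$, we get $r|\partial_rp|\le13+C_\psi r$. The second bound follows for $\tau$ close to $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the degree is not zero, then $\sup_r|\psi(t,r)|\ge\pi$ for all $t\in(T_-,T_+)$. By Lemma~\ref{lem:extend} and Theorem~\ref{thm:weak} with $\eps=1$, every compact subinterval of $(T_-,T_+)$ has length at most $C_1E(\bs\psi)$. This proves the last assertion.

If $T_+=\infty$, then (i) follows from Theorem~\ref{thm:time}, since \eqref{eq:R} holds for large $R$. From now on we assume that $T:=T_+<\infty$.

\textbf{The upper bound.} The local energy identity reads
\[
\frac{\mathrm d}{\mathrm dt}E(\bs\psi(t);t-\tau)=\Big(\frac12B^2+\sin^2\psi\Big)(t,t-\tau),\qquad t>\tau.
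\]
We integrate it along the ray $\tau=2t-T$, from the axis up to the radius $T-t$. If $2t-T\ge\tau_*$, then Proposition~\ref{prop:typeI} gives $E(\bs\psi(t);T-t)\le73(T-t)$.

\textbf{The lower bound.} Let $c>0$ be a small absolute constant. Suppose that $E(\bs\psi(t_2);T-t_2)\le c(T-t_2)$ for some $t_2<T$ with $2t_2-T\ge\tau_*$. After a translation and a rescaling, $t_2=0$ and $T=1$. Thus
\[
E(\bs\psi(0);1)\le c,\qquad|\partial_rp(0,r)|\le56\quad\text{for }r\in[1/4,1].
\]
The energy bound implies that $|\psi(0,r)-k\pi|\lesssim c^{1/2}$ on $[1/4,1]$ for some $k\in\bZ$. Define
\[
u_0:=r(\psi(0,r)-k\pi),\qquad u_1:=r\partial_t\psi(0,r),\qquad p_0:=u_1+u_0'=p(0,\cdot)-k\pi.
\]
Then $|u_0(1)|\lesssim c^{1/2}$, and
\[
\int_0^1\big(u_1^2+(u_0')^2\big)\ud r=\int_0^1\big((\partial_t\psi)^2+(\partial_r\psi)^2\big)r^2\ud r+u_0(1)^2\lesssim c.
\]
On $[1/4,1]$, the function $p_0$ is $O(c^{1/2})$ in $L^2$ and has a bounded derivative. Therefore $|p_0|\lesssim c^{1/3}$ there.

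We now truncate the data. For small $a>0$, let $\zeta$ be a smooth cut-off with values in $[0,1]$, equal to $1$ on $[0,1+a]$ and to $0$ on $[1+2a,\infty)$. Fix $\vartheta\in C_c^\infty(2,3)$ with $\int\vartheta=1$, and set
\[
\alpha:=\int_0^\infty\zeta u_0'\ud r,\qquad\wt u_0(r):=\int_0^r(\zeta u_0'-\alpha\vartheta)\ud\rho,\qquad\wt u_1:=\zeta u_1.
\]
The data $\wt{\bs\psi}_0:=(\wt u_0/r,\wt u_1/r)$ are regular, and they agree with $\bs\psi(0)-(k\pi,0)$ for $r\le1+a$. We have $\alpha\to u_0(1)$ as $a\to0$, and $\wt u_1+\wt u_0'=\zeta p_0-\alpha\vartheta$. Since $u_0$ and $u_1$ are smooth, for sufficiently small $a$ we obtain
\[
E(\wt{\bs\psi}_0)\lesssim c,\qquad\sup_{r\ge1/4}|\wt u_1+\wt u_0'|\lesssim c^{1/3}.
\]
If $c$ is small enough, then $\wt{\bs\psi}_0$ satisfies \eqref{eq:R} with $R=1/4$.

Let $\wt\psi$ be the corresponding solution, with maximal time $\wt T_+$. By finite speed of propagation, $\wt\psi=\psi-k\pi$ for $r\le a$ and $0\le t<\min(1,\wt T_+)$. Applying (L1) to both solutions, we find that $\wt T_+=1$. But Theorem~\ref{thm:time} says that $\wt T_+\le1/2$ or $\wt T_+=\infty$. This contradiction proves the lower bound with $c_*=c$.
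\end{proof}

\end{document}
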